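\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\ts}{\mathsf{t}}
\newcommand{\sss}{\mathsf{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Nonuniqueness in inverse hyperbolic problems with data on the whole boundary for all times.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Dirichlet-to-Neumann operator, given for all times on the whole boundary of a bounded domain in $\R^n$, $n\geq 2$, does not determine a smooth real potential in the wave equation of a Lorentzian metric. The metric is explicit and has no horizons: any two points whose times differ by more than a fixed constant are joined by a timelike curve. The two potentials differ only in an arbitrarily small neighborhood of one point of space-time. When the potential is unknown, the conformal class of the metric is not determined either. For the flat wave operator in a convex domain we obtain nonuniqueness on time intervals almost twice as long as the one that suffices for time-independent coefficients.
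\end{abstract}

\section{Introduction.}

Let $\Omega\subset\R^n$, $n\geq 2$, be a smooth bounded connected domain. We study the equation
\begin{equation}\label{eq}
\Box_gu+V(t,x)u=0\quad\mbox{in}\ \R\times\Omega,\qquad
\Box_g=-|g|^{-1/2}\partial_j|g|^{1/2}g^{jk}\partial_k,
\end{equation}
where $g$ is a smooth Lorentzian metric of signature $(-,+,\dots,+)$ and $V$ is smooth and real. In all our examples $dt$ is timelike and $g$ is the Minkowski metric near $\R\times\partial\Omega$. Given $f\in C_0^\infty(\R\times\partial\Omega)$, let $u$ solve (\ref{eq}) with
\begin{equation}
u=0\ \mbox{ for }\ t\ll0,\qquad u|_{\R\times\partial\Omega}=f .
\end{equation}
The Dirichlet-to-Neumann (D-to-N) operator is
\begin{equation}
\Lambda_{g,V}f=\frac{\partial u}{\partial\nu}\Big|_{\R\times\partial\Omega}.
\end{equation}
The problem of finding $V$, or both $g$ and $V$, from $\Lambda_{g,V}$ is known as the Lorentzian Calder\'on problem.

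There are two evident limits to uniqueness. The data are invariant under changes of variables and conformal gauge transformations that are trivial near the boundary. Also, they do not depend on the coefficients in a region that cannot both receive signals from the boundary and send signals to it. The second obstruction is excluded by the following condition:
\begin{equation}\label{C}
\parbox{0.8\textwidth}{there is $T^*$ such that any two points of $\R\times\overline\Omega$ whose times differ by more than $T^*$ are joined by a timelike curve.}
\end{equation}
We show that uniqueness fails even under this condition.

After a translation and a dilation we may assume that $\Omega$ contains the ball $|x|\leq2$. Let $\mathcal H=\{|x|\leq1,\ x_n\geq0\}$. Take $\chi\in C_0^\infty(\R^n)$, $0\leq\chi\leq1$, equal to $1$ near $\mathcal H$ and supported within distance $\frac12$ of $\mathcal H$. Take a smooth odd nondecreasing function $\theta$ with $\theta(t)=0$ for $|t|\leq\frac12$ and $\theta(t)=1$ for $t\geq1$. Put
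\begin{equation}\label{metric}
g=-dt^2+|dx+\theta(t)\chi(x)x\,dt|^2 .
\end{equation}
This is the metric of a radially moving medium. It is independent of $t$ for $t\geq1$ and for $t\leq-1$.

\begin{theorem}\label{T1}
The metric (\ref{metric}) satisfies (\ref{C}). Let $\mathcal U$ be any neighborhood of the origin in $\R\times\Omega$.

(a) There are real $V_\pm\in C^\infty(\R\times\overline\Omega)$, vanishing near $\R\times\partial\Omega$, such that $0\neq V_+-V_-\in C_0^\infty(\mathcal U)$ and
\[
\Lambda_{g,V_+}=\Lambda_{g,V_-}\quad\mbox{on}\ \ \R\times\partial\Omega .
\]

(b) There are a smooth Lorentzian metric $g_+$ and smooth real potentials $V_\pm$, with $g_+=g$ and $V_+=V_-$ outside $\mathcal U$, such that $\Lambda_{g_+,V_+}=\Lambda_{g,V_-}$ on $\R\times\partial\Omega$, while no diffeomorphism fixing the boundary takes $g_+$ to a metric conformal to $g$.
\end{theorem}

The only conformal automorphism of $g$ fixing the boundary is the identity (see \S3), so the two operators in (a) are not equivalent.

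The same construction applies to the flat operator $\Box=\partial_t^2-\Delta$ on a finite time interval.

\begin{theorem}\label{T2}
Suppose that $\Omega$ contains an open half-ball with center $x_0$ and radius $\varrho$, and let $T_0<2\varrho$. There are distinct smooth real potentials $V_\pm$, equal outside an arbitrarily small neighborhood of $(T_0/2,x_0)$, such that the D-to-N operators of $\Box+V_\pm$ coincide on $(0,T_0)\times\partial\Omega$.
\end{theorem}

Let $T_*=\max_{x\in\overline\Omega}\operatorname{dist}(x,\partial\Omega)$. For a convex domain close to the half-ball, $T_*$ is close to $\varrho/2$. Thus $T_0/T_*$ can be any number less than $4$, whereas $T_0>2T_*$ gives uniqueness for time-independent coefficients.

Both theorems follow from a result in Minkowski space. Write $x=(z,y)$ with $y=x_n$, and $w=(t,z)\in\R^n$. For $0<\e<1$ put
\[
B=\{w\in\R^n:|w|<\e\},\qquad U=B\times(-\e,\e).
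\]

\begin{theorem}\label{T3}
Let $q,h\in C_0^\infty(B\times(0,\e))$ be real, with $h\geq0$. Let $L_-=\Box$, and let $L_+$ be the sum of $q$ and the wave operator of $-dt^2+dz^2+(1+h)dy^2$. There are real $W_\pm\in C^\infty(\R^{n+1})$, supported in $\{-\e\leq y\leq0\}$ and equal outside $\overline U$, such that the forward fundamental solutions of $L_++W_+$ and $L_-+W_-$ coincide on $\{y<-\e\}\times\{y<-\e\}$.
\end{theorem}

No smallness of $q$ or $h$ is assumed. The two features needed for Theorem \ref{T1} are that the equality holds for all times and that the operators differ only on a compact set. The difference of two corresponding solutions then stays in one half of a light cone, and outside two such half-cones the geometry can be changed freely.

The potentials $W_\pm$ consist of infinitely many thin layers. In a layer, an oscillating potential converts the incident wave into a high-frequency beam that runs along the layer and is almost invisible from outside. Other potentials steer the beam through $U$ and then convert it back. A change of sign inside $U$ alters the response of the layer by approximately a prescribed operator of rank one. An iteration then removes the difference of the data exactly.

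\medskip
{\bf Remark 1.1} The metric (\ref{metric}) does not satisfy the geometric control condition of [BLR]: every light ray through the origin is trapped in the future or in the past. We do not decide whether that condition gives uniqueness for smooth coefficients. We also claim no bound for the potentials in Theorem \ref{T1} as $|t|\to\infty$.
\qed

\medskip
Time-independent coefficients are recovered by the boundary control method (see [B], [KKL]), which rests on Tataru's theorem [T]. Eskin proved uniqueness under the BLR condition for lower order terms analytic in $t$ [E1], and later for metrics analytic in $t$ [E2]. Smooth time-dependent potentials are determined in Minkowski space from data for all times [St], [RS], and on nontrapping manifolds satisfying curvature bounds [AFO]. Metrics close to the Minkowski metric are treated in [ORS]. Oksanen and Sarkkinen [OS] gave counterexamples on an infinite cylinder, in which the metrics differ on a set that cannot exchange signals with the boundary. Condition (\ref{C}) rules this out. The counterexamples in [LO] concern partial data.

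Oscillating layers that accumulate at a hypersurface are familiar from counterexamples to unique continuation [A], [AB] (see [LLZ] for real potentials). Those constructions produce individual solutions, while here all solutions have to be matched. Our iteration is of Nash--Moser type [N], [M].

Section 2 treats a finite time interval and a small difference of the data (Theorem \ref{Tloc}). Section 3 removes both restrictions and proves Theorems \ref{T1}--\ref{T3}. The construction of one layer, used in \S2, is given in \S4.

\section{The local result.}

For $w,w'\in\R^n$ write $w'\preceq w$ if $t-t'\geq|z-z'|$. An operator on functions of $w$ is {\it causal} if its kernel is supported in $\{w'\preceq w\}$. It has {\it delay} $\tau$ if, in addition, $t-t'\geq\tau$ on the support. Put
\[
\J=\{(w,w'):\ w'\preceq w_*\preceq w\ \mbox{ for some }w_*\in\overline B\}.
\]
Operators with kernels supported in $\J$ form a two-sided ideal among the causal operators. We identify operators with their kernels.

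The Fourier transform is always applied after multiplication by $e^{-t}$. The variable dual to $w$ is $\xi=(\omega,\zeta)$. Then $\Box=\kappa^2-\partial_y^2$, where $\kappa$ is the multiplier
\begin{equation}\label{kappa}
\kappa(\xi)=\big((1+i\omega)^2+|\zeta|^2\big)^{1/2},\qquad
\Re\kappa\geq1,\qquad \Re\kappa\,\Im\kappa=\omega .
\end{equation}
The operators $\kappa^{\pm1}$ and $e^{-s\kappa}$, $s\geq0$, are causal convolutions. The forward fundamental solution of $\Box$ is $G_0=(2\kappa)^{-1}e^{-|y-y'|\kappa}$. All solutions below vanish for $t\ll0$. Where $\Box u=0$, we split $u$ into the right-moving and left-moving waves
\[
u_r=\tfrac12(u-\kappa^{-1}u_y),\qquad u_l=\tfrac12(u+\kappa^{-1}u_y).
\]

Let $y_0\leq0$. A {\it pair above $y_0$} consists of operators $P_\pm=L_\pm+W_\pm$, where $W_\pm\in C_0^\infty(\{y>y_0\})$ are real and equal outside $\overline B\times\R$. Let $G_\pm$ be their forward fundamental solutions. The {\it reflection operators} $R_\pm$ at the level $y_0$ are defined by
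\begin{equation}\label{refl}
G_\pm=G_0+e^{-(y_0-y)\kappa}R_\pm(2\kappa)^{-1}e^{-(y_0-y')\kappa},\qquad y,y'\leq y_0 .
\end{equation}
Equivalently, $u_l=R_\pm u_r$ at $y=y_0$ for all solutions of $P_\pm u=0$ in $y\geq y_0$. We write $D=R_+-R_-$.

\begin{lemma}\label{Lsmooth}
The operators $R_\pm$ are causal, with a positive delay and smooth real kernels. The kernel of $D$ is supported in $\J$.
\end{lemma}

{\bf Proof:} Causal vectors of $L_+$ are causal for $\Box$, since $h\geq0$. The statements on supports follow from
\[
G_\pm-G_0=-G_\pm(P_\pm-\Box)G_0,\qquad G_+-G_-=-G_+(P_+-P_-)G_- .
\]
Let $\eta$ be dual to $y$. On the bicharacteristics of $L_\pm$ we have $\dot\eta=O(\eta^2)$, so $dy/dt$ does not change sign. Let $\varphi$ be a compactly supported distribution located to the left of the coefficients of $P_\pm-\Box$. By propagation of singularities ([H], Theorem 26.1.1), the singularities of $(P_\pm-\Box)G_0\varphi$ lie on rays with $dy/dt>0$. Those of $(G_\pm-G_0)\varphi$ lie on the forward continuations of these rays. Hence $G_\pm-G_0$ has a smooth kernel in a neighborhood of $\{y,y'\leq y_0\}$.
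\qed

\medskip
A potential placed in a slab $y_1<y<y_0$ of free space has four causal scattering operators, defined by
\[
u_l(y_1)=\rr\,u_r(y_1)+\ts'u_l(y_0),\qquad u_r(y_0)=\ts\,u_r(y_1)+\rr'u_l(y_0).
\]
If the slab is put in front of a medium with reflection operator $R$, the reflection operator at $y_1$ is (cf. [Re])
\begin{equation}\label{comp}
\mathcal M(R)=\rr+\ts'R(1-\rr'R)^{-1}\ts .
\end{equation}
Consequently
\begin{equation}\label{diff}
\mathcal M(R_+)-\mathcal M(R_-)=\ts'(1-R_+\rr')^{-1}(R_+-R_-)(1-\rr'R_-)^{-1}\ts .
\end{equation}

For an operator $A$ let $\hat A(\xi,\xi')$ be the kernel of $e^{-t}Ae^t$ in the Fourier representation. For an integer $m\geq0$ and $N\geq1$ put
\[
\|A\|_{m,N}=\|\la\xi/N\ra^m\hat A\|_{L^2}+\|\la\xi'/N\ra^m\hat A\|_{L^2},\qquad \|A\|_m=\|A\|_{m,1}.
\]
Let $|A|_{m,N}$ be the largest of the $L^2$ operator norms of $\la\xi/N\ra^j\hat A\la\xi'/N\ra^{-j}$, $|j|\leq m$. This norm is submultiplicative, $|e^{-s\kappa}|_{m,N}\leq1$, and
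\begin{gather}
|A|_{m,N}\leq\|A\|_{m,N}\asymp\|A\|_0+N^{-m}\|A\|_m,\label{norm1}\\
\|A_1AA_2\|_{m,N}\leq|A_1|_{m,N}\|A\|_{m,N}|A_2|_{m,N},\nonumber\\
\|(e^{-s\kappa}-1)A\|_{m,N}+\|A(e^{-s\kappa}-1)\|_{m,N}\leq CsN\|A\|_{m+1,N}.\label{norm2}
\end{gather}

Fix an interval $I=[t_1,t_2]$. Two operators {\it coincide on $I$} if their kernels are equal for $t<t_2$, $t'>t_1$. For causal operators this relation respects sums and products. Let $\E A$ be obtained by restricting the kernel to $\{t\leq t_2,\ t'\geq t_1\}$ and extending it in $t$ and $t'$ by Seeley's reflection formula [Se], cut off at distance $1$. The map $\E$ is bounded in every norm $\|\cdot\|_m$, hence in $\|\cdot\|_{m,N}$ uniformly in $N$. It uses only smaller values of $t$ and larger values of $t'$. It therefore preserves causality, delay, and support in $\J$. Kernels supported in $\J$ are mapped to kernels supported in a fixed compact set.

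Let $e_0=(1,0,\dots,0)\in\R^n$. We call real functions $f_1,f_0$ {\it admissible at scale $N$} if
\[
|\partial^\gamma f_i|\leq C_\gamma N^{|\gamma|},\qquad \operatorname{supp}f_i\subset\{|w-w^i|\leq c_0/N\},
\]
where $(w^1-4e_0/N,\ w^0+4e_0/N)\in\J$. The small constant $c_0=c_0(n)$ is fixed in \S4, and the constants $C_\gamma$ are those produced by Lemma \ref{Lframe}. We put
\begin{equation}\label{dM}
d=N^{-p},\qquad M=d^{-8},\qquad \ts_0=e^{-2d\kappa},
\end{equation}
where $p=p(n)\geq2$ is chosen below. Constants $C$ may depend on $n,\e,I,p$ and the order of the norm. Exponents denoted by $c$ depend only on $n$, and not on $p$ or $m$.

\begin{lemma}\label{Llayer}
There is $p_1=p_1(n,p)$ with the following property. Let $N$ be large, let $f_1,f_0$ be admissible at scale $N$, and let $\beta\in\R$, $|\beta|\leq N^{-p_1}$. Put $\Pi=\beta\kappa^{-1}(f_1\otimes f_0)$. There are real $W_\pm\in C_0^\infty(\R^n\times(-d,d))$, equal outside $B\times(-d,d)$ and supported within distance $1$ of $\{w^0\preceq w\preceq w^1\}$, such that
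\begin{equation}\label{Wk}
\|W_\pm\|_{C^k}\leq C_kN^{p_1(k+1)}|\beta|^{1/(2n+1)} .
\end{equation}
For either sign, all $m$, and all $N'\geq N$, the scattering operators of the slab $|y|<d$ satisfy
\begin{equation}\label{lay1}
|\sss|_{m,N'}\leq Cd\quad(\sss=\rr,\ \rr',\ \ts-\ts_0,\ \ts'-\ts_0),\qquad
\|\rr\|_{m,M}+\|\rr'\|_{m,M}\leq Cd .
\end{equation}
Moreover, write $[\sss]=\sss_+-\sss_-$ and $e=C(N^{n+1}d|\beta|+N^{-2m})$. Then, for any operator $A$,
\begin{gather}
\|[\rr]-\Pi\|_{m,N}+\|[\rr']-\Pi\|_{m,N}\leq e,\label{lay2}\\
\|([\ts']-\Pi)A\|_{m,N}+\|A([\ts]-\Pi)\|_{m,N}\leq e\,(|A|_{m,N}+\|A\|_{4m,M}).\label{lay3}
\end{gather}
\end{lemma}

This lemma is proved in \S4. We call these potentials, translated in $y$, a {\it layer of scale $N$}. They oscillate much faster than $N$, and it is essential that the errors in (\ref{lay2}), (\ref{lay3}) are nevertheless measured at scale $N$.

\begin{lemma}\label{Lframe}
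Let $F$ be a smooth real kernel supported in a fixed compact part of $\J$. For large $N$ there is a sum $F^\flat=\sum_{j=1}^J\beta_jf_{1j}\otimes f_{0j}$, with $J\leq N^c$ and with factors admissible at scale $N$, such that for all $m\geq5n$ and $1\leq N_-\leq N$
\begin{equation}\label{frame}
\max_j|\beta_j|+\|F^\flat\|_{m,N_-}+(N/N_-)^m\|F-F^\flat\|_0\leq CN^c\|F\|_{m-1,N_-}.
\end{equation}
\end{lemma}

{\bf Proof:} Take a Whitney partition of unity in the interior of $\J\subset\R^{2n}$. We choose it so that the double of a cube of side $\ell$ has distance between $10\ell$ and $C\ell$ from the complement of $\J$. Expand each piece of $F$ in a real Fourier series on the doubled cube, and multiply by a product of cutoffs in $w$ and $w'$ equal to $1$ on the support of that piece. This gives $F=\sum_\nu\beta_\nu f_{1\nu}\otimes f_{0\nu}$. To the mode $k$ on a cube of side $\ell$ assign the frequency $\mu_\nu=\la k\ra/\ell$. Then $|\partial^\gamma f_{i\nu}|\leq C_\gamma\mu_\nu^{|\gamma|}$, and $\mu_\nu\leq\mu$ for at most $C\mu^{2n+1}$ terms.

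Since $F$ is flat on $\partial\J$, Taylor's formula shows that a piece rescaled to the unit cube has $C^r$ norm at most $C\ell^r\|F\|_{C^r}$. Thus $|\beta_\nu|\leq C\mu_\nu^{-r}\|F\|_{C^r}$. Taking $r=0$ and $r=m-n-2$ and using Sobolev's inequality, we get
\[
|\beta_\nu|\leq CN_-^{n+1}\la\mu_\nu/N_-\ra^{-(m-n-2)}\|F\|_{m-1,N_-}.
\]
Let $F^\flat$ be the sum of the terms with $\mu_\nu\leq N$. Summation gives (\ref{frame}). Finally, split the factors of these terms by a partition of unity at scale $c_0/N$. They become admissible, and the number of terms is multiplied by at most $CN^{2n}$.
\qed

\medskip
We now define a {\it stage of scale $N$}. Given a pair above $y_0$, let $Q=(1+R_-)^{-1}$, which on $I$ is a finite Neumann series. Apply Lemma \ref{Lframe} to
\[
F=\E(\kappa QDQ).
\]
For $j=1,\dots,J$ in turn, add on the left the layer with $\Pi_j=-\beta_j\kappa^{-1}(f_{1j}\otimes f_{0j})$. This is possible if $|\beta_j|\leq N^{-p_1}$ for all $j$. It gives a pair above $y_0-2Jd$, with a new difference $D'$. The stage does not depend on the index $m$ in the next lemma.

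\begin{lemma}\label{Lstage}
Let $p=p(n)$ be large, $m\geq5n$ and $N_-\leq N$. Suppose that $R_\pm$ and $Q$ coincide on $I$ with causal operators, denoted by the same letters, for which
\begin{equation}\label{back}
|R_\pm|_{4m,N'}+|Q|_{4m,N'}+\|R_\pm\|_{4m,M}\leq N_-\quad\mbox{for all }N'\geq N_- .
\end{equation}
Put $\delta=\|\E D\|_{m,N_-}$. Then $|\beta_j|\leq CN^c\delta$. If the stage is possible and $N$ is large, depending on $m$, then
\begin{equation}\label{stage}
\|\E D'\|_{m,N}\leq CN^c\big((N_-/N)^m\delta+d\,\delta+N^{-2m}\big).
\end{equation}
\end{lemma}

{\bf Proof:} We have $F=\E(\kappa Q(\E D)Q)$, so $\|F\|_{m-1,N_-}\leq CN^3\delta$. This bounds $\beta_j$. Write $R=R_-$ and
\[
D^\flat=(1+R)\kappa^{-1}F^\flat(1+R).
\]
On $I$ we have $D-D^\flat=(1+R)\kappa^{-1}(F-F^\flat)(1+R)$. We use this identity for the norm $\|\cdot\|_0$. For the norm $\|\cdot\|_m$ we estimate $\E D$ and $D^\flat$ separately, using $N^{-m}\|A\|_m\leq(N_-/N)^m\|A\|_{m,N_-}$. By (\ref{frame}) and (\ref{norm1}),
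\begin{equation}\label{flat}
\|\E(D-D^\flat)\|_{m,N}\leq CN^c(N_-/N)^m\delta .
\end{equation}

Let $R_{\pm,j}$ be obtained from $R_\pm$ by applying (\ref{comp}) for the first $j$ layers. By (\ref{lay1}) and induction on $j$, the operator $R_{\pm,j}-\ts_0^jR_\pm\ts_0^j$ is $O(jN^2d)$ in the norms $|\cdot|_{4m,N'}$, $N'\geq N$, and $\|\cdot\|_{4m,M}$. In particular, these norms of $R_{\pm,j}$ are at most $2N$. By (\ref{diff}), the differences $D_j=R_{+,j}-R_{-,j}$ satisfy
\begin{equation}\label{rec}
D_j=X_jD_{j-1}Y_j+H_j,\qquad |X_j-\ts_0|_{m,N}+|Y_j-\ts_0|_{m,N}\leq CNd .
\end{equation}
Here $H_j=\mathcal M_+(A)-\mathcal M_-(A)$ with $A=R_{-,j-1}$. Put
\[
A_\pm=A(1-\rr_\pm'A)^{-1}=(1-A\rr'_\pm)^{-1}A .
\]
Then
\[
H_j=[\rr]+[\ts']A_+\ts_++\ts_-'A_+[\rr']A_-\ts_++\ts_-'A_-[\ts].
\]
Replace the four brackets by $\Pi_j$, using (\ref{lay2}) and (\ref{lay3}). Next replace $\ts_+,\ts'_-$ by $\ts_0$, and $A_\pm$ by $\ts_0^{j-1}R\ts_0^{j-1}$. Finally remove the powers of $\ts_0$ by (\ref{norm2}), using $\|\Pi_j\|_{m+1,N}\leq C|\beta_j|$. We obtain, for $0\leq i\leq J$,
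\[
\|\ts_0^iH_j\ts_0^i-(1+R)\Pi_j(1+R)\|_{m,N}\leq CN^c(d\,\delta+N^{-2m}).
\]
We may start the recursion (\ref{rec}) from $\E D$ without changing its result on $I$. Thus on $I$
\[
D'=\ts_0^J(\E D)\ts_0^J-D^\flat+H,\qquad \|H\|_{m,N}\leq CN^c(d\,\delta+N^{-2m}).
\]
The operator $H'=\ts_0^J(\E D)\ts_0^J-\E D$ satisfies $\|H'\|_0\leq CJdN\delta$ and $N^{-m}\|H'\|_m\leq2(N_-/N)^m\delta$. Together with (\ref{flat}) this proves (\ref{stage}).
\qed

\medskip
From now on $c$ is an integer exceeding the exponents in Lemmas \ref{Lframe} and \ref{Lstage}, and $p\geq c+10$ is fixed. A stage then has thickness at most $2N^{-10}$. The next lemma provides (\ref{back}).

\begin{lemma}\label{Lback}
For each $m$ there is $N_*(m)$ with the following property. Start from a pair whose reflection operators $R^0_\pm$ have delay $\tau$ and satisfy $\|\E R_\pm^0\|_{4m}\leq K$, where $K\geq1$. Perform finitely many stages with scales in $[N_*(m),N_-]$, each at least twice the preceding one. Then the resulting pair satisfies (\ref{back}) for all $N\geq N_-$, provided that $N_-\geq C(m,k)K^{k^2}$. Here $k$ is an integer greater than $|I|/\tau$.
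\end{lemma}

{\bf Proof:} We drop the sign. Iterating (\ref{comp}) and expanding the inverses, we write $R$ as a sum over multiple reflections. On $I$ the sum is finite, since every reflection has a positive delay. Each term is a product of reflections $\rr_j,\rr_j',\E R^0$, separated by products of consecutive transmissions, and it is determined by its sequence of reflections. By (\ref{lay1}), for large $N_*$ each product of transmissions has norm $|\cdot|_{4m,N'}$ at most $2$. Also the sum of the norms of all $\rr_j,\rr'_j$ is $O(N_*^{-1})$, both in $|\cdot|_{4m,N'}$ and in $\|\cdot\|_{4m,M}$.

Terms with more than $k$ factors $\E R^0$ vanish on $I$. Let $S$ be the sum of the terms with no such factor, and $S'$ the sum of those with between $1$ and $k$ of them. Both series converge geometrically, $S'$ has delay $\tau$, and
\[
|S|_{4m,N'}+\|S\|_{4m,M}\leq\tfrac12,\qquad \|S'\|_{4m,N'}\leq C(m,k)K^k .
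\]
On $I$ we have $R=S+S'$ and
\[
(1+R)^{-1}=\sum_{i=0}^k\big(-(1+S)^{-1}S'\big)^i(1+S)^{-1}.
\]
These operators satisfy (\ref{back}).
\qed

\begin{theorem}\label{Tloc}
Consider a family of pairs above $y_0$, depending on a parameter $\mu\to\infty$, whose reflection operators have a common delay $\tau>0$. Suppose that for every $m$
\begin{equation}\label{hyp}
\|\E R_\pm\|_m\leq\mu^{C_m},\qquad \|\E D\|_m=O(\mu^{-\infty}).
\end{equation}
Let $y_1<y_0$ and $k$ be given. For large $\mu$ one can add potentials supported in $y_1<y<y_0$, with $C^k$ norms at most $1/\mu$, to obtain a pair above $y_1$ with $R_+=R_-$ on $I$.
\end{theorem}

{\bf Proof:} We perform infinitely many stages, grouped in finite blocks numbered $j=j_0,j_0+1,\dots$. In block $j$, consecutive scales are related by $N=N_-^{1+1/j}$. They will always be so large that $N\geq2N_-$. Denote by $\delta_m(N)$ the norm $\|\E D\|_{m,N}$ after the stage of scale $N$, and put $m_j=(c+10)(j+1)+5n$.

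Suppose that $m\geq m_j$, that (\ref{back}) holds, and that $N$ is large depending on $m$. Then (\ref{stage}) gives
\[
\delta_m(N)\leq N^{-5}\delta_m(N_-)+N^{-5j-5}.
\]
For real $\sigma\leq4j$ we have $N_-^{-\sigma}\leq N^{4-\sigma}$. Hence
\begin{equation}\label{gain}
\delta_m(N_-)\leq N_-^{-\sigma}\quad\Longrightarrow\quad
\delta_m(N)\leq N^{-\min(\sigma+1/2,\,4j)} .
\end{equation}

Throughout block $j$ we shall have (\ref{back}) with $m=m_j$, and
\begin{equation}\label{inv}
\delta_{m_j}(N_-)\leq N_-^{-4(j-1)} .
\end{equation}
If $j_0$ is large, (\ref{inv}) and Lemma \ref{Lstage} bound all coefficients of the next stage by $N^{-j}\leq N^{-p_1}$. So that stage is possible, and (\ref{inv}) persists by (\ref{gain}).

To start block $j_0$, take $N_-=\mu^C$, with $C\geq1$ so large that Lemma \ref{Lback} applies to the initial pair with $m=m_{j_0}$. Then (\ref{inv}) holds for large $\mu$ by (\ref{hyp}).

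To pass from block $j$ to block $j+1$, continue block $j$ until the scale exceeds $N_*(m_{j+1})$. Use the pair reached at that moment as the initial pair in Lemma \ref{Lback}. By Lemma \ref{Lsmooth} it has some finite $K$ and some $\tau>0$. Hence (\ref{back}) holds with $m=m_{j+1}$ at all sufficiently late stages. By (\ref{gain}), after finitely many further stages of block $j$ we have $\delta_{m_{j+1}}(N)\leq N^{-4j}$, with $N$ as large as we wish. This is (\ref{inv}) for $j+1$.

By (\ref{Wk}), a layer of scale $N$ in block $j$ has $C^r$ norm at most $C_rN^{p_1(r+1)-j/(2n+1)}$. A stage has at most $N^c$ layers, and $j\to\infty$. So the sum of all layers converges in every $C^r$. Its $C^k$ norm is at most $1/\mu$ if $j_0$ and $\mu$ are large. It has compact support, and its thickness is $O(\mu^{-10})$.

At the level $y_1$, the difference for a partial sum is $e^{-s\kappa}De^{-s\kappa}$ with $s\geq0$, and this tends to zero on $I$. By the energy estimate, forward solutions depend continuously on the potential. Therefore $R_+=R_-$ on $I$ in the limit.
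\qed

\section{The global step.}

A high potential barrier, common to both operators, makes the difference of their reflection operators small. It need not be switched on until shortly before this difference appears.

\begin{lemma}\label{Lext}
Let $t_1<t_0<t_2$, and suppose that a pair above $y_0$ has $R_+=R_-$ on $[t_1,t_0]$. Let $y_1<y_0$ and $k$ be given. One can add potentials supported in $y_1<y<y_0$, with $C^k$ norms at most $2^{-k}$ on $\{t\leq t_0-1\}$, to obtain a pair above $y_1$ with $R_+=R_-$ on $I=[t_1,t_2]$.
\end{lemma}

{\bf Proof:} Let $y_2=(y_0+y_1)/2$. Take
\[
Z=\psi(t)\chi_1(z)\chi_0(y),
\]
where the factors are in $C_0^\infty$ and have values in $[0,1]$. Here $\chi_0$ is supported in $(y_2,y_0)$ and equals $1$ on some interval, and $\chi_1=1$ for $|z|\leq|t_2|+3$. The function $\psi$ vanishes for $t\leq t_0-1$, is nondecreasing for $t\leq t_0$, and equals $1$ on $[t_0,t_2+1]$. Add $\mu^2Z$ to both operators, and let $R_\pm^\mu$, $D^\mu$ refer to the level $y_2$. By Theorem \ref{Tloc} it suffices to verify (\ref{hyp}).

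Let $(P_\pm+\mu^2Z)u=\varphi$, and let $E(t)$ be the usual energy of $u$ plus $\int(1+\mu^2Z)|u|^2$. For $t\leq t_2$,
\[
E'\leq\Big(C+\frac{\mu^2\psi'}{1+\mu^2\psi}\Big)E+C\|\varphi(t)\|^2_{L^2}.
\]
So the forward solution operator $G^\mu$ has $L^2$ norm $O(\mu)$ on bounded time intervals up to $t_2$. With $G=G_\pm$ we have, for any $r$,
\begin{equation}\label{born}
G^\mu=\sum_{j<2r}(-\mu^2GZ)^jG+\mu^{4r}(GZ)^rG^\mu(ZG)^r .
\end{equation}
The operators $(GZ)^jG$, $j\geq1$, do not depend on $\mu$. They have smooth kernels near $\{y,y'\leq y_2\}$, by the proof of Lemma \ref{Lsmooth}. Since $G$ gains one derivative, for large $r$ the last term has a kernel that is polynomially bounded in $C^m$ on compact sets. This proves the first bound in (\ref{hyp}).

Let $f$ be smooth and supported in a fixed bounded part of $\{t>t_1\}$. By (\ref{diff}), applied to the barrier,
\[
D^\mu f=\ts'(1-R_+\rr')^{-1}Df',\qquad f'=(1-\rr'R_-)^{-1}\ts f .
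\]
Here $f'$ is the right-moving wave at $y_0$ generated by $f$. By (\ref{born}), its $L^2$ norm for $t\leq t_2$ is at most $\mu^C\|f\|_{C^s}$, with fixed $C$ and $s$. Hence all derivatives of $Df'$ are $O(\mu^C\|f\|_{C^s})$, with the same $C$. Also $Df'$ is supported in the future of $\overline B$ and in $\{t\geq t_0\}$. There $\psi\chi_1=1$ up to time $t_2$. By causality, we may therefore replace $\rr'$ and $\ts'$ in $\ts'(1-R_+\rr')^{-1}$ by the scattering operators of $\mu^2\chi_0(y)$. These are the multipliers
\[
\rr'=2\kappa\,\Gamma(y_0,y_0)-1,\qquad \ts'=2\kappa\,\Gamma(y_2,y_0),
\]
where $\Gamma$ is the kernel of $(-\partial_y^2+\mu^2\chi_0+\kappa^2)^{-1}$.

We have $|\kappa^2+\lambda|\geq1$ for all $\lambda\geq0$. By the spectral theorem, this resolvent maps $H^{-1}(\R)$ to $H^1(\R)$ with norm at most $C\la\xi\ra^2$, uniformly in $\mu$. So $|\rr'|+|\ts'|\leq C\la\xi\ra^3$. Suppose $|\kappa|\leq\mu/2$. Where $\chi_0=1$, the function $v=\Gamma(\cdot,y_0)$ solves $v''=(\mu^2+\kappa^2)v$. Hence $v$ and $v'$ are exponentially small in $\mu$ on a smaller interval. Cutting off $v$ there and using the resolvent bound again, we find that $v(y_2)$ is exponentially small. Thus, for all $\xi$ and $l$,
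\[
|\ts'(\xi)|\leq C_l\la\xi\ra^{l+3}\mu^{-l}.
\]
The Neumann series for $(1-R_+\rr')^{-1}$ has on $I$ a number of terms independent of $\mu$. It follows that $|D^\mu f|\leq C_l\mu^{-l}\|f\|_{C^s}$ for $t\leq t_2$ and all $l$.

All derivatives of the kernel of $D^\mu$ are polynomially bounded. Taking for $f$ approximate delta functions whose width is a large negative power of $\mu$, we see that the kernel is $O(\mu^{-\infty})$ on $I$. By interpolation the same holds for its derivatives.
\qed

\medskip
{\bf Proof of Theorem \ref{T3}:} For the pair $L_\pm$ we have $D=0$ on $[-2,-1]$, because $D$ is supported in $\J$. Lemma \ref{Lext} extends the equality $R_+=R_-$ to $[-2,2]$. By (\ref{refl}), this equality is equivalent to that of the fundamental solutions to the left of the potentials, on the same interval. Our operators are formally self-adjoint, so their backward fundamental solutions are the transposes of the forward ones. Hence the lemma also holds with time reversed.

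For $k=2,3,\dots$ we pass from $[-k,k]$ to $[-k,k+1]$, and then to $[-k-1,k+1]$. We use successive slabs of total thickness less than $\e$. The potentials added in these two steps have $C^k$ norms at most $2^{-k}$ on $\{|t|\leq k-1\}$. So the sums $W_\pm$ converge in $C^\infty(\R^{n+1})$. They are equal outside $\overline U$, and the equality of the fundamental solutions passes to the limit.
\qed

\medskip
Now let $P_\pm=L_\pm+W_\pm$ be the operators of Theorem \ref{T3}, and put
\[
\mathcal C=\{|x|\leq|t|+3\e,\ \ y\geq-2\e\}.
\]

\begin{lemma}\label{Lglue}
Let $u$ be a smooth solution of $P_-u=0$ near $\mathcal C\cap\{t\leq\e\}$, vanishing for $t\ll0$. There is $v\in C^\infty(\R^{n+1})$, supported in $\mathcal C\cap\{t\geq-\e\}$, such that $P_+v=(P_--P_+)u$.
\end{lemma}

{\bf Proof:} The past and the future of $\overline U$ lie in $\{|x|\leq|t|+3\e\}$. Let $\chi_2(y)$ vanish for $y\leq-2\e$ and equal $1$ for $y\geq-\frac32\e$. Then $\chi_2u$ is defined near the past of $\overline U$. On that past, $P_-(\chi_2u)$ agrees with some $\varphi\in C_0^\infty(\{y<-\e\})$. By finite speed of propagation, $u=G_-\varphi$ on $\overline U$. So $v=G_+\varphi-G_-\varphi$ solves the stated equation and is supported in the future of $\overline U$. By Theorem \ref{T3} it vanishes for $y<-\e$.
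\qed

\medskip
{\bf Proof of Theorem \ref{T1}:} We first verify (\ref{C}). A curve $x(t)$ is timelike if $\dot x=-\theta\chi x+\mathbf u$ with $|\mathbf u|<1$. The drift is radial and vanishes for $|x|\geq\frac32$. From any point of $\overline\Omega$ we can reach $|x|\leq2$ in bounded time. Then take $\mathbf u$ orthogonal to $x$, of length $\frac12$, turning $x$ toward the half-axis $\{z=0,\ y\leq0\}$. The curve stays in $|x|\leq2$ and reaches the half-axis in time at most $4\pi$. On the half-axis the drift is at most $\frac12$, so we can continue to $x=0$ in bounded time. The same argument works backward in time. Since the line $x=0$ is timelike, (\ref{C}) follows.

Put
\[
a(t)=\exp\int_0^t\theta(s)\,ds,\qquad \tilde t=\int_0^ta(s)\,ds,\qquad \tilde x=a(t)x .
\]
This is a diffeomorphism of $\R^{n+1}$, equal to the identity for $|t|\leq\frac12$. Where $\chi=1$ we have
\[
-d\tilde t^{\,2}+d\tilde x^2=a^2g .
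\]
Moreover $a\geq1$ and $|\tilde t|\leq a$. The latter is clear for $|t|\leq1$, and $a-|\tilde t|$ is constant for $|t|\geq1$. Regard $\mathcal C$ and $P_\pm$ as given in the variables $(\tilde t,\tilde x)$. In the variables $(t,x)$, the set $\mathcal C$ then lies in $\{|x|\leq1+3\e,\ x_n\geq-2\e\}$.

Take $\chi_3\in C_0^\infty(\R^n)$ equal to $1$ near $\mathcal H$ and supported where $\chi=1$. Take $\e$ so small that $\overline U\subset\mathcal U\cap\{|t|<\frac12\}$ and $\chi_3=1$ near $\mathcal C$. With $\rho=a^{(n-1)/2}$ define
\begin{gather*}
g_-=g,\qquad V_-=\chi_3\,(a^2W_--\rho^{-1}\Box_g\rho),\\
g_+=g+h\,dy^2,\qquad V_+=V_-+q+W_+-W_- .
\end{gather*}
The conformal transformation law of the wave operator gives
\[
(\Box_{g_\pm}+V_\pm)(\rho u)=a^2\rho\,P_\pm u\quad\mbox{near }\mathcal C .
\]
Write the solution of the boundary value problem for $\Box_g+V_-$ as $\rho u$, and let $v$ be given by Lemma \ref{Lglue}. Then $\rho(u+v)$ solves the equation for $\Box_{g_+}+V_+$ in all of $\R\times\Omega$. It equals $\rho u$ near the boundary and for $t\ll0$. Hence $\Lambda_{g_+,V_+}=\Lambda_{g,V_-}$.

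For (a) take $h=0$ and $q\neq0$. Then $V_+-V_-=q$ for $y>0$.

For (b) take $h\neq0$. Suppose that $\Phi$ is a conformal diffeomorphism from $g$ to $g_+$ fixing the boundary. Its differential is the identity along the boundary, so by Liouville's theorem $\Phi$ is the identity near the boundary. In dimension $n+1\geq3$, conformal maps of a connected manifold that agree on an open set agree everywhere. Thus $\Phi$ is the identity outside $\overline U$. (For $h=0$ this argument shows that $\Phi$ is the identity everywhere.) Take a null segment of $g$ with constant $z$, passing through $\{h>0\}$, with endpoints just outside $\overline U$. Its image is a $g_+$-causal curve with the same endpoints. The image is also causal for the flat metric, so it is the segment itself. But the segment is spacelike for $g_+$ where $h>0$, a contradiction.
\qed

\medskip
{\bf Proof of Theorem \ref{T2}:} We may assume that the half-ball is $\{|x|<\varrho,\ y>0\}$. Take $h=0$ and $q\neq0$, and translate $P_\pm$ and $\mathcal C$ by $T_0/2$ in $t$ and by $3\e$ in $y$. For small $\e$, the part of $\mathcal C$ with $0\leq t\leq T_0$ lies over a compact subset of the half-ball. Extend a solution $u$ of $P_-u=0$ by zero for $t<0$, and apply Lemma \ref{Lglue}. Then $P_+(u+v)=0$, and $u+v$ has the same initial and boundary data as $u$.
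\qed

\section{Proof of Lemma \ref{Llayer}.}

{\bf The potentials.} By admissibility there is a point $w_*$, at distance at least $1/N$ from the complement of $B$, such that
\[
w_*-w^0=s(1,\nu)+s_0e_0,\qquad w^1-w_*=s'(1,\nu')+s_0'e_0 .
\]
Here $|\nu|=|\nu'|=1$, $s,s'\geq0$ and $s_0,s_0'\geq2/N$. Choose null vectors $v_j=(1,\nu_j)$, $1\leq j\leq2n$, with the following properties:

(i) $\nu_n=\nu_{n+1}$, the vector $\nu$ is among $\nu_1,\dots,\nu_n$, and $\nu'$ is among $\nu_{n+1},\dots,\nu_{2n}$;

(ii) each of the groups $v_1,\dots,v_n$ and $v_{n+1},\dots,v_{2n}$ is a basis of $\R^n$. The modulus of its determinant and all coordinates of $e_0$ in it are bounded below by a positive constant depending only on $n$.

For $n=2$ take $\nu_j=1,-1,-1,1$. For $n\geq3$ take a unit vector $\nu_n$ with $|\nu_n\cdot\nu|,|\nu_n\cdot\nu'|\leq0.9$. Complete $\nu,\nu_n$ to a basis of $\R^{n-1}$ by an orthonormal basis of their orthogonal complement. Then add the unit vector opposite to the sum of these $n-1$ vectors. Do the same with $\nu',\nu_n$.

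We obtain a broken line with vertices $w_0=w^0,\dots,w_n=w_*,\dots,w_{2n}=w^1$, where
\[
w_j-w_{j-1}=s_jv_j,\qquad s_j\geq4c_1/N,\qquad 0<c_1=c_1(n)<1 .
\]
For $i\neq0,n,2n$ let $a_i$ be a cutoff at scale $1/N$, equal to $1$ for $|w-w_i|\leq c_1/(2N)$ and supported in $|w-w_i|\leq c_1/N$. Put $a_0=f_0$ and $a_{2n}=f_1$. Let $a_n\geq0$ be a bump at scale $1/N$, supported in $|w-w_n|\leq c_0/N$, with integral $N^{-n}$. By (ii) we can fix $c_0<c_1$ so small that the following holds. If a broken line with the directions of one group joins the supports at the two ends of that group, then $a_i=1$ at its intermediate vertices.

Put $\lambda=M^5$, and let $\lambda_j=\lambda$ for $j\leq n$ and $\lambda_j=\lambda^2$ for $j>n$. Define
\[
\sigma_j=\lambda_j(1,-\nu_j),\qquad\sigma_0=\sigma_{2n+1}=0,\qquad
\vartheta_i=\sigma_{i+1}-\sigma_i\quad(0\leq i\leq2n).
\]
Then $\sigma_j\cdot v_j=0$. The covectors $\vartheta_0,\vartheta_n,\vartheta_{2n}$ are null, and the other $\vartheta_i$ have no time component. Fix $\phi\in C_0^\infty(-\frac12,\frac12)$ with $\int\phi^{2n+1}=1$, and set
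\[
W_i=\alpha\,a_i(w)\phi(y/d)\cos(\vartheta_i\cdot w),\qquad W_\pm=\sum_{i\neq n}W_i\pm W_n .
\]
The number $\alpha$ is defined by
\begin{equation}\label{alpha}
\beta=-\frac{(-16)^{-n}\,\alpha^{2n+1}\lambda^{-3n}dN^{-n}}{|\det(v_1,\dots,v_n)\det(v_{n+1},\dots,v_{2n})|}.
\end{equation}
Changing the signs of both $\beta$ and $f_1$ if necessary, we have $\alpha\geq0$. For large $p_1$ we get (\ref{Wk}) and $\alpha\leq\lambda^{-4n}$.

\medskip
{\bf The multiple scattering series.} Fix one sign, absorb it into $W_n$, and write $W=\sum W_i$. Let $\Xi=(\xi,\eta)$ be dual to $(w,y)$, and put $\rho=|(\zeta,\eta)|$. The multiplier of $G_0$ is $((1+i\omega)^2+\rho^2)^{-1}$, which has modulus at most $1$. Put
\[
\T=W(1+G_0W)^{-1},\qquad \T_i=W_i(1+G_0W_i)^{-1}.
\]
An incident free wave $u$ produces the solution $u-G_0\T u$. Thus each of the operators $\sss=\rr,\rr',\ts-\ts_0,\ts'-\ts_0$ has the form
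\begin{equation}\label{sform}
\sss f=-\frac1{2\kappa}\int\phi_1(y/d)e^{-\kappa(d\pm y)}\,\T\big(\phi_1(y/d)e^{-\kappa(d\pm y)}f\big)\,dy .
\end{equation}
Here $\phi_1\in C_0^\infty(-\frac34,\frac34)$ equals $1$ on $[-\frac12,\frac12]$. The two signs are equal for reflections and opposite for transmissions. The Fourier transform in $y$ of $\phi_1(y/d)e^{-\kappa(d\pm y)}$ satisfies, for every $l$,
\begin{equation}\label{ebound}
|b_\pm(\xi,\eta)|\leq C_ld\,\la d\Re\kappa\ra^{-l}\la d(\eta\pm\Im\kappa)\ra^{-l}.
\end{equation}

The supports of the $W_i$ are ordered in time, with gaps of at least $2c_1/N$. Grouping equal indices in the Born series, we get by causality
\begin{equation}\label{chain}
\T=\sum_{i_1<\dots<i_s}(-1)^{s-1}\T_{i_s}G_1\cdots G_1\T_{i_1}.
\end{equation}
Here the kernel of $G_1$ is that of $G_0$ times $\varphi(N(t-t'))$, where $\varphi$ is smooth, vanishes on $(-\infty,c_1]$, and equals $1$ on $[2c_1,\infty)$. The multiplier of $G_1$ is
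\begin{equation}\label{G1}
\hat G_1(\Xi)=\frac{\psi(\omega-\rho)-\psi(\omega+\rho)}{2i\rho},\qquad
\psi(\sigma)=\int\varphi(Nt)e^{-(1+i\sigma)t}\,dt .
\end{equation}
Integration by parts in $t$ gives $|\psi(\sigma)|+|\psi'(\sigma)|\leq C_l\la\sigma/N\ra^{-l}$ and
\begin{equation}\label{G1b}
|\hat G_1(\Xi)|\leq C_l\la(|\omega|-\rho)/N\ra^{-l}.
\end{equation}
(For $\rho\leq1$ one integrates by parts with $\rho^{-1}\sin\rho t$ kept in the amplitude.)

Write each cosine as a sum of two exponentials. Then $\T_i=\sum_{k\in{\bf Z}}\T_{i,k}$, where $k$ is the number of factors $e^{i\vartheta_i\cdot w}$ minus the number of factors $e^{-i\vartheta_i\cdot w}$. Put
\[
\Phi_l(\Xi)=N^{-n}d\,\la(\xi/N,d\eta)\ra^{-l}.
\]
The Fourier transform of $a_i\phi(y/d)$ is $O(\Phi_l)$ and has bounded $L^1$ norm. So the $j$-fold convolution of its modulus is at most $C_lC^jj^{l+1}\Phi_l$, with $C$ independent of $l$. Summing the Born series we obtain
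\begin{equation}\label{Tb}
|\hat\T_{i,k}(\Xi,\Xi')|\leq C_l\,\alpha\,2^{-|k|}\Phi_l(\Xi-\Xi'-k\vartheta_i).
\end{equation}
The terms with at least two factors $W_i$ satisfy this bound with $\alpha^2$ in place of $\alpha$.

By (\ref{sform}) and (\ref{chain}), $\hat\sss(\xi,\xi')$ is a sum over $i_1<\dots<i_s$ and $k_{i_1},\dots,k_{i_s}$ of integrals over chains of frequencies
\[
\Xi_0=(\xi',\eta_0),\quad \Xi_1,\ \dots,\ \Xi_{s-1},\quad \Xi_s=(\xi,\eta_s).
\]
Put $k_i=0$ for the indices that do not occur. By (\ref{ebound}), (\ref{G1b}) and (\ref{Tb}), the integral of the modulus of one term is at most
\begin{equation}\label{maj}
C_l\,\alpha^s2^{-\sum|k_i|}\,dN^{-n}\Big\la\Big(\xi-\xi'-\sum k_i\vartheta_i\Big)\Big/N\Big\ra^{-l}.
\end{equation}

Let $\mu=\max(|\xi|,|\xi'|)$. Let $\Delta\geq1$ be the largest of the quantities
\begin{gather*}
\Re\kappa(\xi'),\qquad\Re\kappa(\xi),\qquad|\eta_0\pm\Im\kappa(\xi')|,\qquad|\eta_s\mp\Im\kappa(\xi)|,\qquad|k_i|,\\
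|\Xi_j-\Xi_{j-1}-k_{i_j}\vartheta_{i_j}|\quad(1\leq j\leq s),\qquad
\big||\omega_j|-\rho_j\big|\quad(0<j<s),
\end{gather*}
where the two signs are determined by (\ref{sform}). The bounds above allow us to extract any power of $\la d\Delta\ra^{-1}$. Hence the region $\Delta>\max(d^{-2},\mu^{1/4})$ contributes $O((\mu+N)^{-\infty})$ to $\hat\sss$. This is negligible in all our norms. From now on we restrict the sums and integrals to the region
\begin{equation}\label{main}
\Delta\leq\max(d^{-2},\mu^{1/4}).
\end{equation}

\medskip
{\bf High frequencies.} Suppose that $\mu\geq M=d^{-8}$, so that $\Delta\leq\mu^{1/4}$. We claim that $|\xi|\asymp|\xi'|$ in the region (\ref{main}), and that this region is empty for the reflections.

Assume $|\xi'|=\mu$; otherwise reverse the chain. By (\ref{kappa}),
\[
|\zeta|^2+(\Im\kappa)^2=\omega^2+(\Re\kappa)^2-1 .
\]
So $\Xi_0$ and $\Xi_s$, like the other $\Xi_j$, are within $O(\Delta)$ of the cone $|\omega|=\rho$. We move all $\Xi_j$ to this cone by $O(\Delta)$. Then $|\omega_0|\asymp\mu$. The identity $\Re\kappa\Im\kappa=\omega$ gives
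\[
|\eta_0|\gtrsim\mu/\Delta\gg\Delta .
\]

At each step of the chain $\eta$ changes by $O(\Delta)$. So does $\omega$, if the corresponding $\vartheta_i$ has no time component. Otherwise the step takes a null vector $\Xi$ to a null vector $\Xi+r\vartheta+\Xi^*$. Here $r\in\R$, $\Xi^*=O(\Delta)$, and $\vartheta=(1,-\nu_j,0)$ for some $j$. With $(\cdot,\cdot)$ denoting the Lorentz product, this implies
\[
2r(\Xi+\Xi^*,\vartheta)=-2(\Xi,\Xi^*)-(\Xi^*,\Xi^*).
\]
As long as $|\omega|\asymp\mu$ and $|\eta|\gtrsim\mu/\Delta$, the right side is $O(\mu\Delta)$, while
\[
|(\Xi,\vartheta)|\geq|\omega|-|\zeta|\geq\frac{\eta^2}{2|\omega|}\gtrsim\frac\mu{\Delta^2}\gg\Delta .
\]
Thus $r=O(\Delta^3)=O(\mu^{3/4})$. By induction, $\omega_s=\omega_0+O(\mu^{3/4})$ and $\eta_s=\eta_0+O(\Delta)$. Hence $|\xi|\asymp|\xi'|$, and $\omega_s\eta_s$ has the sign of $\omega_0\eta_0$. For a reflection these two signs must be opposite, since $\Im\kappa$ has the sign of $\omega$. The claim follows.

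By (\ref{maj}) we now have $\|\rr\|_{m,M}+\|\rr'\|_{m,M}\leq C\alpha M^n+O(N^{-\infty})\leq Cd$.

\medskip
{\bf Low frequencies.} Suppose that $\mu\leq CM^2$. Then $|k_i|\leq\Delta\leq CM^{1/2}$ and
\[
\sum_{j=1}^{2n}(k_{j-1}-k_j)\sigma_j=\sum_{i=0}^{2n}k_i\vartheta_i=\xi-\xi'+O(\Delta)=O(M^2).
\]
If $k_{j-1}\neq k_j$ for some $j>n$, then by (ii) the left side has size $\gtrsim\lambda^2$. If this happens only for some $j\leq n$, it has size $\gtrsim\lambda$. Both are impossible. So all $k_i$ are equal to the same integer $k$, and $\sum k_i\vartheta_i=0$.

We can now apply Schur's test to (\ref{maj}) with the weight $\la\xi/N'\ra^j\la\xi'/N'\ra^{-j}$, $N'\geq N$. This weight is bounded for $\mu\geq M$, and it is at most $C\la(\xi-\xi')/N\ra^{|j|}$ for $\mu\leq M$. This completes the proof of (\ref{lay1}).

\medskip
{\bf The difference of the two layers.} Let $\Theta$ be the Fourier projection onto $|\xi|\leq M^2$. We prove that
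\begin{equation}\label{low}
\|\Theta[\sss]-\Pi\|_{m,N}\leq e
\end{equation}
for all four operators. The same argument applies to $[\sss]\Theta$.

By the high frequency claim, $|\xi|\leq M^2$ implies $\mu\leq CM^2$. So all $k_i$ equal $k$. Changing the sign of $W_n$ multiplies such a term by $(-1)^k$. Thus only odd $k$ contribute to $[\sss]$. Then all $2n+1$ factors occur in (\ref{chain}), and
\[
\Xi_j=k\sigma_j+\tilde\Xi_j,\qquad \tilde\Xi_j=O(M^2).
\]
Since $\lambda=M^5$, we have for $1\leq j\leq2n$
\begin{equation}\label{par}
|\omega_j|-\rho_j=(\operatorname{sgn}k)\,v_j\cdot\tilde\xi_j+O(M^{-1}).
\end{equation}
The integrand therefore decays rapidly in $v_j\cdot\tilde\xi_j/N$ by (\ref{G1b}), and in $(\tilde\xi_j-\tilde\xi_{j-1})/N$ by (\ref{Tb}). Since $v_1,\dots,v_n$ form a basis, it decays rapidly in $\mu/N$. So the last factor in (\ref{maj}) can be replaced by $\la\mu/N\ra^{-l}$. By (\ref{alpha}) and $\alpha\leq\lambda^{-4n}$, the terms with more than $2n+1$ factors $W_i$ contribute at most
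\[
C_l\,\alpha^{2n+2}dN^{-n}\la\mu/N\ra^{-l}\leq C_l\,d|\beta|\la\mu/N\ra^{-l}.
\]

There remain the two terms with $k=\pm1$ in which each $W_i$ occurs once. By (\ref{G1}) and (\ref{par}),
\[
\hat G_1(\Xi_j)=\frac{k}{2i\lambda_j}\,\psi(v_j\cdot\xi_j)
+O\big(d\lambda_j^{-1}\la v_j\cdot\xi_j/N\ra^{-l}\big).
\]
Replace each $\hat G_1$ by its leading term. Also replace both exponentials in (\ref{sform}) by $1$, which changes $b_\pm$ by $O(d^2\la\xi\ra\la d\xi\ra^l\la d\eta\ra^{-l})$. The total error in the kernel is at most $C_lNd|\beta|\la\mu/N\ra^{-l}$. Its norm $\|\cdot\|_{m,N}$ is at most $CN^{n+1}d|\beta|$.

In the new integrals, the region where some $|\tilde\Xi_j|$ exceeds $d^{-3/2}$ is negligible, and its complement lies in (\ref{main}) and in $\{|\xi|\leq M^2\}$. So we may drop these two restrictions. Now $\psi(v_j\cdot\xi)$ is the multiplier of
\[
I_jf(w)=\int\varphi(Nr)f(w-rv_j)\,dr .
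\]
This operator commutes with multiplication by $e^{ik\sigma_j\cdot w}$, because $\sigma_j\cdot v_j=0$. All oscillating factors therefore cancel. The integral in $y$ equals $d$. Adding the terms with $k=\pm1$ and doubling, we obtain
\[
-(-16)^{-n}\alpha^{2n+1}\lambda^{-3n}d\ \kappa^{-1}a_{2n}I_{2n}a_{2n-1}\cdots a_1I_1a_0 .
\]
On the support of the integrand in this product, the cutoffs $\varphi$ and the factors $a_i$ with $i\neq0,n,2n$ equal $1$. The change of variables $(r_j)\mapsto\sum r_jv_j$ in each of the two groups gives
\[
a_{2n}I_{2n}\cdots I_1a_0=
\frac{\int a_n\,dw}{|\det(v_1,\dots,v_n)\det(v_{n+1},\dots,v_{2n})|}\ f_1\otimes f_0 .
\]
By (\ref{alpha}) the main term is exactly $\Pi$, and (\ref{low}) follows.

For $\mu\geq M^2$ we have $(\mu/M)^{4m}\geq\mu^{2m}$. Hence, for any operator $A_1$,
\[
\|(1-\Theta)A_1\|_m+\|A_1(1-\Theta)\|_m\leq CM^{-2m}\|A_1\|_{4m,M}.
\]
Apply this with $A_1=[\rr],\ [\rr'],\ [\ts']A,\ A[\ts]$, and use (\ref{lay1}) with $N'=M$. Together with (\ref{low}) this gives (\ref{lay2}) and (\ref{lay3}).
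\qed

\begin{thebibliography}{9999}
\bibitem[A]{A} Alinhac, S., 1983, Non-unicit\'e du probl\`eme de Cauchy, Ann. of Math. 117, 77-108
\bibitem[AB]{AB} Alinhac, S. and Baouendi, M. S., 1995, A non uniqueness result for operators of principal type, Math. Z. 220, 561-568
\bibitem[AFO]{AFO} Alexakis, S., Feizmohammadi, A. and Oksanen, L., 2022, Lorentzian Calder\'on problem under curvature bounds, Invent. Math. 229, 87-138
\bibitem[B]{B} Belishev, M., 1997, Boundary control in reconstruction of manifolds and metrics (the BC method), Inverse Problems 13, R1-R45
\bibitem[BLR]{BLR} Bardos, C., Lebeau, G. and Rauch, J., 1992, Sharp sufficient conditions for the observation, control and stabilization of waves from the boundary, SIAM J. Control Optim. 30, 1024-1065
\bibitem[E1]{E1} Eskin, G., 2007, Inverse hyperbolic problems with time-dependent coefficients, Comm. in PDE 32, 1737-1758, arXiv:math/0508161
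\bibitem[E2]{E2} Eskin, G., 2017, Inverse problems for general second order hyperbolic equations with time-dependent coefficients, Bull. Math. Sci. 7, 247-307
\bibitem[H]{H} H\"ormander, L., 1985, The Analysis of Linear Partial Differential Operators IV (Berlin: Springer)
\bibitem[KKL]{KKL} Katchalov, A., Kurylev, Y. and Lassas, M., 2001, Inverse boundary spectral problems (Boca Raton: Chapman \& Hall)
\bibitem[LLZ]{LLZ} Liao, Z., L\"u, Q. and Zhang, X., 2026, Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk, arXiv:2610.25327
\bibitem[LO]{LO} Liimatainen, T. and Oksanen, L., 2022, Counterexamples to inverse problems for the wave equation, Inverse Probl. Imaging 16, 467-479
\bibitem[M]{M} Moser, J., 1966, A rapidly convergent iteration method and non-linear partial differential equations I, Ann. Scuola Norm. Sup. Pisa 20, 265-315
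\bibitem[N]{N} Nash, J., 1956, The imbedding problem for Riemannian manifolds, Ann. of Math. 63, 20-63
\bibitem[ORS]{ORS} Oksanen, L., Rakesh and Salo, M., 2026, Semiglobal uniqueness for the Lorentzian Calder\'on problem, arXiv:2608.13116
\bibitem[OS]{OS} Oksanen, L. and Sarkkinen, M., 2026, Counterexamples to the Lorentzian Calder\'on problem, arXiv:2604.20320
\bibitem[Re]{Re} Redheffer, R., 1962, On the relation of transmission-line theory to scattering and transfer, J. Math. and Phys. 41, 1-41
\bibitem[RS]{RS} Ramm, A. and Sj\"ostrand, J., 1991, An inverse problem of the wave equation, Math. Z. 206, 119-130
\bibitem[Se]{Se} Seeley, R., 1964, Extension of $C^\infty$ functions defined in a half space, Proc. Amer. Math. Soc. 15, 625-626
\bibitem[St]{St} Stefanov, P., 1989, Uniqueness of the multi-dimensional inverse scattering problem for time dependent potentials, Math. Z. 201, 541-559
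\bibitem[T]{T} Tataru, D., 1995, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, Comm. in PDE 20, 855-884
\end{thebibliography}
\end{document}
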